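\documentclass[12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[A zero-one law for the dimension of invariant measures]{A zero-one law for the dimension of invariant measures of generalized interval exchanges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in every genus and for almost every rotation number, a $C^{2+\beta}$ generalized interval exchange transformation with zero mean nonlinearity (for instance, an affine one) either is $C^1$ conjugate to a standard interval exchange or has an invariant measure of Hausdorff and packing dimension zero. With no assumption on the nonlinearity, the dimension equals one only if the conjugacy is $C^1$.
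\end{abstract}

\maketitle

\section{Introduction}

A \textit{generalized interval exchange transformation} (GIET) of class $C^r$ is a bijection $f$ of $I=[0,1)$ for which $I$ can be cut into $d\geq 2$ half-open intervals $I_a$, $a\in\A$, so that each branch $f|_{I_a}$ extends to an increasing $C^r$ diffeomorphism between closed intervals. The order of the intervals before and after applying $f$ is recorded by a permutation $\pi$, which we always assume irreducible. We call $f$ \textit{affine} if its branches are affine. If they are translations, $f$ is a standard \textit{interval exchange transformation} (IET), determined by $\pi$ and by the vector $\lambda\in\R^d_+$ of lengths. GIETs arise as first return maps of flows on closed surfaces, whose \textit{genus} $g\geq1$ is determined by $\pi$. Circle diffeomorphisms, and circle homeomorphisms whose derivative has finitely many jumps (\textit{breaks}), give GIETs of genus one.

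In this setting the continued fraction algorithm is replaced by Rauzy--Veech induction. We say that $f$ has \textit{rotation number} $T=(\pi,\lambda)$ if the induction follows the same infinite path for $f$ and for the IET $T$. For almost every $\lambda$ the map $T$ is minimal and uniquely ergodic \cite{Ma,Ve}. In that case $f$ is semi-conjugate to $T$ by a continuous monotone map $h$ (see \cite{MMY10}), and it has a unique invariant probability measure $\mu$, given on intervals by $\mu(J)=|h(J)|$. We study its \textit{Hausdorff} and \textit{packing dimensions}
\[ \dim_H(\mu)=\inf_{\mu(E)=1}\dim_H(E)\ \leq\ \dim_P(\mu)=\inf_{\mu(E)=1}\dim_P(E). \]

On the circle, and for typical rotation numbers, three behaviours are known. Smooth diffeomorphisms are smoothly linearizable by the theorems of Herman \cite{He} and Yoccoz \cite{Yo84}, so the dimension is one. For multicritical circle maps $\mu$ is singular \cite{Kh,GS}, but Trujillo \cite{Tr1} proved that $\dim_H(\mu)>0$ for every Diophantine rotation number. For maps with breaks $\dim_H(\mu)=0$. This is due to Khanin and Koci\'c \cite{KK} when the \textit{mean nonlinearity}
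\[ \cN(f)=\int_I D\log Df(x)\,dx \]
is not zero, and to Trujillo \cite{Tr2}, for typical positions of the breaks, when $\cN(f)=0$. Among these maps, then, only those with critical points can have an intermediate dimension. One would like to know whether this is a feature of the circle or a general law.

In higher genus the question was open even for affine maps. For typical rotation numbers, an affine GIET which is not smoothly conjugate to $T$ was known to have a singular invariant measure; see Cobo \cite{Co} and Trujillo and Ulcigrai \cite{TU}. The dimension was studied by Berk, Fr\k{a}czek, Kotlewski and Trujillo \cite{BFKT} for rotation numbers of hyperbolic periodic type. These form a countable set, and intermediate values do occur there. Our main result shows that such values are exceptional.

\begin{thm}\label{thm:main}
For every irreducible permutation $\pi$ and Lebesgue almost every $\lambda$ the following holds. Let $f$ be a GIET of class $C^{2+\beta}$, $0<\beta\leq 1$, with rotation number $T=(\pi,\lambda)$ and invariant measure $\mu$. Suppose that $f$ is not conjugate to $T$ by a $C^1$ diffeomorphism of $[0,1]$.
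\begin{itemize}
\item If $\cN(f)=0$ then
\[ \dim_H(\mu)=\dim_P(\mu)=0. \]
\item If $\cN(f)\neq0$ then
\[ \dim_H(\mu)\leq\dim_P(\mu)<1. \]
\end{itemize}
\end{thm}

The two assertions are proved in Propositions \ref{prop:zero} and \ref{prop:nonzero}. The full measure set of rotation numbers does not depend on $f$, and $f$ is allowed to have wandering intervals. The first assertion determines the dimension for all affine maps with these rotation numbers, and it can also be read as a rigidity theorem.

\begin{cor}\label{cor:main}
For almost every IET $T$ the following holds.
\begin{enumerate}
\item The invariant measure of an affine GIET with rotation number $T$ has dimension one if the vector of logarithms of its slopes lies in the stable space of the Kontsevich--Zorich cocycle, and dimension zero otherwise.
\item If a $C^{2+\beta}$ GIET with zero mean nonlinearity has rotation number $T$ and its semi-conjugacy $h$ is H\"older continuous, then $h$ is a $C^1$ diffeomorphism.
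\end{enumerate}
\end{cor}

Every vector orthogonal to $\lambda$ is the log-slope vector of such an affine map \cite{MMY10}, while the stable space has dimension $g$. So dimension zero is the general case as soon as $d\geq3$.

We finish the introduction with some remarks on the proof and on its relation to earlier work. Ghazouani and Ulcigrai \cite{GU} showed that the log-slopes of the renormalizations of $f$ either diverge or return to a bounded set. In the first case the dimension is easily seen to be zero. In the second case, if $\cN(f)=0$, the log-slopes approach a vector in the central Oseledets space of the Kontsevich--Zorich cocycle; compare \cite{GU,BT}. The difficult case is when this vector is not zero. The geometry of $f$ is then bounded at most scales, and one might expect a positive dimension, as in the periodic case. In genus one this fails because of large partial quotients \cite{Tr2}. For $g\geq2$ we find a different cause: \textit{the central Oseledets vector is not integrable} (Proposition \ref{prop:heavy}). This is the main new point of the paper. To prove it we write the coordinates of this vector, along a horocycle, as the real boundary values of abelian integrals which are holomorphic on a Teichm\"uller disc. If they were integrable, Schwarz reflection would make them analytic, and we show that this can only happen on a torus. The use of real boundary values and reflection is borrowed from Kotani's theory of Schr\"odinger operators \cite{Ko}. The study of the cocycle by Hodge theory on Teichm\"uller discs goes back to Kontsevich and Forni; see \cite{Fo}.

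For $g=1$, apart from the regularity required, what is new in Theorem \ref{thm:main} is the packing dimension. For $g\geq2$ and $\cN(f)\neq0$ we do not know whether the dimension must vanish. The argument of \cite{KK} needs the long, almost periodic orbits to carry a definite part of the Lebesgue measure, and we see no reason for this to hold in higher genus.

\section{Preliminaries}

We write $|\cdot|$ both for the Lebesgue measure of a set and for the maximum norm of a vector. The corresponding norm of a matrix $Z$ is $\|Z\|$, and $Z^{-T}$ is its inverse transpose. The letters $c,C$ stand for positive constants which may change from line to line.

\subsection{Rauzy--Veech induction}\label{sc:RV}

We refer to \cite{Yo10} and \cite[Sections 3 and 4]{AGY} for the facts recalled here. Fix $\pi$, and let $\Omega$ be the antisymmetric matrix such that the IET $(\pi,\lambda)$ translates $I_a$ by $(\Omega\lambda)_a$. The space $H=\Omega\R^d$ has dimension $2g$.

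Let $\Theta\subset\R^d$ be the open cone of suspension data of $\pi$. To $(\lambda,\tau)\in\R^d_+\times\Theta$ Veech's construction associates a translation surface $S=S(\lambda,\tau)$ of genus $g$, with a set $\Sigma$ of $d-2g+1$ marked points, whose vertical flow has $(\pi,\lambda)$ as a return map. It comes with a basis of $H_1(S,\Sigma;\Z)$ on which the defining holomorphic differential has periods $\zeta_a=\lambda_a+i\tau_a$. We use this basis to identify $H_1(S,\Sigma;\R)$ with $\R^d$. Then $H=H_1(S;\R)$ is the kernel of the boundary map $\partial:\R^d\to\R^\Sigma$, whose image is the space $\R^\Sigma_0$ of vectors with zero sum. Up to sign, $\Omega\zeta$ is the Poincar\'e dual of the defining differential.

Suppose that the induction of $(\pi,\lambda)$ follows a loop of the Rauzy diagram. Let $Z$ be the matrix whose $(a,a')$ entry counts the visits of the new interval $a$ to the old interval $a'$ before its return. Then $S(\lambda,\tau)$ is isomorphic to $S(Z^{-T}\lambda,Z^{-T}\tau)$, and the isomorphism acts on $\R^d$ by $Z$. The matrix $Z$ preserves $H$ and its intersection form, and $\partial Z=\partial$ by \cite[Proposition 7.6]{Yo10}.

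We use the acceleration of Avila, Gou\"ezel and Yoccoz \cite[Section 4]{AGY}, built from a sufficiently long loop at $\pi$. It provides a product $\cC\subset\R^d_+\times\Theta$ of two open convex cones such that the section
\[ X=\Big\{\xi=(\lambda,\tau)\in\cC \ \Big|\ \sum_a\lambda_a=1,\ \operatorname{area}S(\lambda,\tau)=1\Big\} \]
has the following properties.
\begin{itemize}
\item The closure of $X$ is a compact subset of $\R^d_+\times\Theta$.
\item The first return of the normalized induction to $X$ has the form
\[ \sigma(\lambda,\tau)=(e^{r}Z^{-T}\lambda,\ e^{-r}Z^{-T}\tau),\qquad Z=Z(\xi),\quad r=r(\xi). \]
It is invertible and ergodic for an invariant probability measure $m$ whose density with respect to Lebesgue measure is bounded above and below.
\item All entries of $Z$ are at least $2$. Hence $r\geq\log2$, and $\|Z\|$ is comparable to $e^r$.
\item The matrices $Z_k=Z(\sigma^k\xi)$ depend only on $\lambda$ for $k\geq0$, and only on the direction of $\tau$ for $k<0$. Each of them is locally constant on an open set of full measure.
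\item $\int e^{\epsilon r}\,dm<\infty$ for some $\epsilon>0$.
\end{itemize}
We put $Z_{j,k}=Z_{k-1}\cdots Z_j$ and $Z_{k,j}=Z_{j,k}^{-1}$ for $j\leq k$, and
\[ \sigma^k\xi=(\lambda^k,\tau^k),\qquad r_k=\sum_{0\leq j<k}r(\sigma^j\xi),\qquad \theta=\int r\,dm. \]
Functions on $X$ are extended to $\cC$ so as to be invariant under rescaling $\lambda$ and $\tau$ separately.

By Oseledets' theorem, for almost every $\xi$ there is a splitting $\R^d=E^u\oplus E^c\oplus E^s$ according to the sign of the Lyapunov exponents. By Forni's theorem \cite{Fo} (see also \cite{AV}), $H=E^u\oplus E^s$, and both summands are Lagrangian. The lowest exponent is $-\theta$. It is simple, and its Oseledets line is $\R\,\Omega\lambda$. The spaces $E^u$ and $E^u\oplus E^c$ are determined by the past, hence by $\tau$. For $b\in\R^\Sigma_0$ we define the \textit{central vector} $w_b(\xi)$ as the unique vector of $E^c(\xi)$ with $\partial w_b(\xi)=b$. It is linear in $b$ and satisfies
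\[ Z(\xi)w_b(\xi)=w_b(\sigma\xi). \]
Let $P^u_j,P^s_j$ be the projections associated with the splitting at $\sigma^j\xi$. Oseledets' theorem also gives $\chi>0$ and a measurable function $F\geq1$, with $\log F(\sigma^j\xi)=o(|j|)$ almost everywhere, such that $|w_b|\leq F|b|$ and, for $n\geq0$,
\begin{equation}\label{eq:oseledets}
\|Z_{j-1}\|\,\big(\|Z_{j,j+n}P^s_j\|+\|Z_{j,j-n}P^u_j\|\big)\leq F(\sigma^j\xi)\,e^{-\chi n}.
\end{equation}

We call $\xi$ \textit{typical} if these conclusions hold at $\xi$, and if Birkhoff's theorem holds at $\xi$ for a certain countable family of integrable functions. This family consists of the functions averaged in Section \ref{sc:proof}, and it does not depend on $f$.

\subsection{Dynamical partitions}\label{sc:partitions}

We will recognize smooth conjugacies through the following standard lemma.

\begin{lem}\label{lem:GH}
Let $T$ be uniquely ergodic and without connections. If $h$ is a homeomorphism and the Birkhoff sums of $\log Df$ are uniformly bounded, then $h$ is a $C^1$ diffeomorphism.
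\end{lem}

\begin{proof}
By the Gottschalk--Hedlund theorem for IETs \cite[Section 3]{MMY12}, there is a function $\psi$, continuous on $[0,1]$, with $\log Df\circ h^{-1}=\psi\circ T-\psi$. The measure $e^{-\psi\circ h}dx$ is $f$-invariant, so it is a multiple of $\mu=dh$.
\end{proof}

For almost every $T$, finitely many steps of the induction lead, after rescaling, to an IET $(\pi,\lambda)$ such that $\xi=(\lambda,\tau)$ is a typical point of $X$ for some $\tau$. The corresponding return map of $f$ has the same regularity and mean nonlinearity as $f$, and its invariant measure has the same dimensions. If it satisfies the hypotheses of Lemma \ref{lem:GH}, so does $f$. We may therefore assume that \textit{$f$ has rotation number $(\pi,\lambda)$, where $\xi=(\lambda,\tau)\in X$ is typical}.

Let $f_k:I^k\to I^k$ be the return map of $f$ which corresponds to $\sigma^k\xi$. Denote its intervals by $I^k_a$ and their return times by $q^k_a$. The intervals $f^j(I^k_a)$, $0\leq j<q^k_a$, are the \textit{floors} of the \textit{tower} over $I^k_a$. The floors of the $d$ towers are the atoms of the \textit{dynamical partition} $\cP_k$ of $I$, and $\cP_k(x)$ is the atom containing $x$. These partitions are nested, and
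\begin{equation}\label{eq:measure}
\mu(I^k)=e^{-r_k},\qquad c\,e^{-r_k}\leq\mu(J)\leq e^{-r_k}\quad\text{for all }J\in\cP_k .
\end{equation}
As the entries of $Z_k$ are at least $2$, every atom of $\cP_k$ contains at least two floors of each tower of level $k+1$. In particular $\mu(I^{k+1})<\mu(I^k_a)$ for every $a$. Thus $I^{k+1}\subset I^k_{a_0}$, where $a_0$ labels the leftmost interval.

Let $\eta=D\log Df$ and $V=\int_I|\eta|$. The floors of a tower are disjoint. So if an iterate of $f$ takes a floor to another floor of the same tower, or is a branch of $f_k$, then the logarithm of its derivative has oscillation at most $V$. We refer to this as \textit{bounded distortion}. It implies that, for $x,x'\in I^k_a$ and $0\le j\leq q^k_a$,
\begin{equation}\label{eq:lipschitz}
\left|\log\frac{Df^j(x)}{Df^j(x')}\right|\leq\sup|\eta|\sum_{i<j}|f^i(x)-f^i(x')|\leq C\,\frac{|x-x'|}{|I^k_a|}.
\end{equation}

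Each of the $2d$ endpoints of the intervals $I_a$ corresponds to a point of $\Sigma$. The \textit{boundary} of $f$ is the vector $b=b(f)\in\R^\Sigma$ obtained by adding up, for each marked point, the values of $\log Df$ at the corresponding right endpoints and subtracting its values at the corresponding left endpoints. The entries of $b(f)$ add up to $\cN(f)$. If $f$ is affine with log-slope vector $\omega$, then $b(f)=\partial\omega$. The boundary is invariant under induction, so $b(f_k)=b(f)$; see \cite[Section 3.1]{MMY12} and \cite[Lemma 2.7.1]{GU}.

Define the \textit{log-slope vector} $\omega_k\in\R^d$ and the number $V_k\leq V$ by
\[ \omega_k(a)=\log\frac{|f_k(I^k_a)|}{|I^k_a|},\qquad V_k=\max_a\ \osc_{I^k_a}\log Df_k . \]
Then $|\log Df_k-\omega_k(a)|\leq V_k$ on $I^k_a$, and therefore
\begin{equation}\label{eq:pseudo}
|\omega_{k+1}-Z_k\omega_k|\leq V_k\|Z_k\|,\qquad |\partial\omega_k-b|\leq 2dV_k .
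\end{equation}

\subsection{Hausdorff and packing dimension}

The packing dimension of $\mu$ is the essential supremum of the upper pointwise dimension
\[ \limsup_{\epsilon\to0}\frac{\log\mu([x-\epsilon,x+\epsilon])}{\log\epsilon}; \]
see \cite[Chapter 10]{Fa}. We only need the following consequence.

\begin{lem}\label{lem:dimension}
If $\liminf_n-\frac1n\log|\cP_n(x)|\geq\Lambda>0$ for $\mu$-almost every $x$, then $\dim_P(\mu)\leq\theta/\Lambda$.
\end{lem}

\begin{proof}
Given a small $\epsilon$, choose $n$ with $|\cP_n(x)|\leq\epsilon<|\cP_{n-1}(x)|$. By \eqref{eq:measure}, the quotient above is at most $(r_n+C)/(-\log|\cP_{n-1}(x)|)$. Finally $r_n/n\to\theta$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sc:proof}

Except in Section \ref{sc:heavy}, which is only about the cocycle, $\xi$ is a fixed typical point and $f$ is a $C^{2+\beta}$ GIET as in Section \ref{sc:partitions}, with boundary $b$. Constants may depend on $f$ and $\xi$.

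\subsection{Geometry of the renormalizations}

The results of this subsection are versions of the dichotomy and of the convergence of renormalizations in \cite{GU}; see also \cite{CS,BT}. We need bounds expressed by functions on $X$, so we give short proofs.

\begin{lem}\label{lem:dichotomy}
There is a measurable function $G\geq1$ on $X$, independent of $f$, such that either $|\omega_k|\to\infty$, or $|\omega_k|\leq C\,G(\sigma^k\xi)$ for all $k\geq 0$. In the second case, if $V_k\to0$ exponentially fast, then $\omega_k-w_b(\sigma^k\xi)\to0$ exponentially fast.
\end{lem}

We call $f$ \textit{divergent} in the first case and \textit{recurrent} in the second.

\begin{proof}
Let $G=\sum_{j\in\Z}e^{-\chi|j|}F\circ\sigma^j$, which grows subexponentially along the orbit of $\xi$. Put $e_j=\omega_j-Z_{j-1}\omega_{j-1}$ and $u=P^u_0\omega_0+\sum_{j\geq1}Z_{j,0}P^u_je_j\in E^u(\xi)$. Decomposing $\omega_k$ along the Oseledets splitting gives
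\[ \omega_k=w_{\partial\omega_k}(\sigma^k\xi)+Z_{0,k}(u+P^s_0\omega_0)+\sum_{1\leq j\leq k}Z_{j,k}P^s_je_j-\sum_{j>k}Z_{j,k}P^u_je_j . \]
By \eqref{eq:oseledets} and \eqref{eq:pseudo}, the series converge and the last two terms together have norm at most
\[ \sum_{j\geq1}V_{j-1}F(\sigma^j\xi)e^{-\chi|j-k|}\leq V\,G(\sigma^k\xi). \]
The vectors $\partial\omega_k$ are bounded. So $|\omega_k|$ grows exponentially if $u\neq0$, and $|\omega_k|\leq C\,G(\sigma^k\xi)$ if $u=0$. If $V_k$ decays exponentially, then so do the last displayed sum and $|\partial\omega_k-b|\,F(\sigma^k\xi)$. This gives the final assertion.
\end{proof}

The next lemma plays the part of the real bounds for critical circle maps.

\begin{lem}\label{lem:bounds}
Let $f$ be recurrent. There is a measurable function $\kappa:X\to(0,1)$, taken from a countable family independent of $f$, such that the numbers $\kappa_k=\kappa(\sigma^k\xi)$ satisfy
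\[ \|Z_k\|\leq\kappa_k^{-1},\qquad \kappa_k\leq Df_k\leq\kappa_k^{-1},\qquad \kappa_k\leq\frac{|J'|}{|J|}\leq1-\kappa_k \]
whenever $J'\in\cP_{k+1}$ is contained in $J\in\cP_k$.
\end{lem}

\begin{proof}
Choose an integer $N\geq V$ with $|\log Df_k|\leq N G(\sigma^k\xi)$ for all $k$. Set $Q=d\|Z\|\exp(NG\|Z\|)$ and $Q_k=Q(\sigma^k\xi)$. The interval $I^k$ is a union of at most $d\|Z_k\|$ atoms of $\cP_{k+1}$, and any two of them which belong to the same tower are related by at most $\|Z_k\|$ iterates of $f_k$. Hence those in the same tower as the longest one have length at least $|I^k|/Q_k$. There is one of these in each $I^k_a$ and one in $I^{k+1}$, so
\[ |I^k_a|\geq|I^k|/Q_k,\qquad |I^{k+1}|\geq|I^k|/Q_k . \]
Comparing an atom of $\cP_{k+1}$ in $I^k$ with the base of its tower, we see that its length is at least $|I^k|/(Q_k^2Q_{k+1})$. By bounded distortion, $\kappa=e^{-N}/(Q^2\cdot Q\circ\sigma)$ gives the lower bound for $|J'|/|J|$. The upper bound follows because $J$ contains at least two atoms of $\cP_{k+1}$. The other inequalities are clear.
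\end{proof}

We write $\delta_{k,n}=\prod_{k\leq j<n}(1-\kappa_j)$. By the ergodic theorem $\delta_{k,n}\to0$ as $n\to\infty$. In particular, if $f$ is recurrent then the mesh of $\cP_n$ tends to zero, and $h$ is a homeomorphism.

We now show that the nonlinearity becomes equidistributed, by a coupling argument in the spirit of \cite{SK}. For a function $\psi$ on $I$ and $x\in I^k_a$, let
\[ \cL_k\psi(x)=\sum_{0\leq j<q^k_a}\psi(f^j(x))\,Df^j(x). \]
Then $D\log Df_k=\cL_k\eta$, and $\int_{I^k_a}\cL_k\psi$ is the integral of $\psi$ over the tower over $I^k_a$.

\begin{lem}\label{lem:mixing}
If $f$ is recurrent, then
\[ |D\log Df_k-\cN(f)\,\cL_k1|\leq Ce^{-ck}\,\cL_k1\qquad\text{on }I^k. \]
In particular, $V_k\leq Ce^{-ck}$ if $\cN(f)=0$.
\end{lem}

\begin{proof}
Let $A_k=\cL_k\eta/\cL_k1$. The number $\cN(f)$ is the mean of $A_k$ for the probability density $\cL_k1$. It is therefore enough to show that the oscillation $O_k$ of $A_k$ on $I^k$ decays exponentially. Let $[A_k]$ be the largest of the $\beta$-H\"older constants of $A_k$ on the intervals $I^k_a$, each rescaled to unit length.

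Let $n>k$ and $x\in I^n$, and let $x_i=f_k^i(x)$ be the visits of $x$ to $I^k$ before it returns to $I^n$. Then
\[ A_n(x)=\sum_i p_i(x)A_k(x_i),\qquad p_i(x)=\frac{Df_k^i(x)\,\cL_k1(x_i)}{\cL_n1(x)},\qquad\sum_ip_i(x)=1 . \]
Hence $O_n\leq O_k$. On each rescaled $I^n_a$ the functions $\log p_i$ are uniformly Lipschitz, by \eqref{eq:lipschitz}. In rescaled coordinates the maps $x\mapsto x_i$ are $e^V\delta_{k,n}$-Lipschitz. So there is $C_0\geq1$ such that
\begin{equation}\label{eq:LY}
[A_n]\leq C_0\,O_k+C_0\,\delta_{k,n}^\beta\,[A_k].
\end{equation}

Fix a rational $\delta>0$ with $4C_0\delta^\beta\leq1/2$. For large enough integers $R,R'$, the conditions
\[ \delta_{k,k+R}\leq\delta,\qquad \kappa_j\geq1/R'\quad\text{for }k\leq j\leq k+R \]
say that $\sigma^k\xi$ belongs to a certain set of positive measure. Thus they hold for a set of times $k$ of positive density. Let $k$ be such a time. Choose an interval $I^k_a$ on which $\cL_k1$ has the largest supremum, and an atom $J\subset I^k_a$ of $\cP_{k+R}$. Take $n=k+R+1$. For every $x\in I^n$ some $x_i$ lies in $J$. The number of visits and the derivative of $f_k$ are controlled by Lemma \ref{lem:bounds}, so the corresponding weight $p_i(x)$ is at least some $\epsilon=\epsilon(R,R',V)>0$. It follows that
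\[ O_{k+R+1}\leq(1-\epsilon)O_k+\epsilon\,\osc_JA_k\leq(1-\epsilon)O_k+\epsilon\,\delta^\beta[A_k]. \]
Let $M_k=\max\{O_k,[A_k]/(4C_0)\}$. The last inequality and \eqref{eq:LY} give $M_n\leq(1-\epsilon/2)M_k$ for all $n>k+R$. We apply this along a sequence of such times $k$ which has positive lower density and gaps larger than $R$. Since $O_n$ is non-increasing, it decays exponentially.
\end{proof}

\subsection{A criterion for dimension zero}

By \eqref{eq:measure}, the $\mu$-measure of $\cP_n(x)$ decays at the fixed exponential rate $\theta$. We want to show that its length decays faster than any exponential. Now $-\log|\cP_n(x)|$ is a sum of non-negative losses, one for each level, and the geometry of $I^k$ is reproduced inside every atom of $\cP_{k-2}$. So it suffices that the losses seen in $I^k$ have infinite mean over $k$. For integers $K,R\geq1$ let
\[ \Gamma_k^{K,R}=\frac1{\mu(I^k)}\int_{I^k}\min\left\{K,\ \log\frac{|I^k|}{|\cP_{k+R}(x)|}\right\}d\mu(x). \]

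\begin{lem}\label{lem:criterion}
Suppose that, for some $R$,
\[ \sup_K\ \liminf_{n\to\infty}\frac1n\sum_{k=2}^ne^{r_{k-2}-r_k}\,\Gamma_k^{K,R}=\infty . \]
Then $\dim_P(\mu)=0$.
\end{lem}

\begin{proof}
Fix $K$ and let $Y_k(x)=\min\{K,\log(|\cP_{k-2}(x)|/|\cP_{k+R}(x)|)\}\geq0$. Each $J\in\cP_{k-2}$ contains a floor $f^j(I^{k-1}_{a_0})$, and hence the interval $f^j(I^k)$. The map $f^j|_{I^k}$ preserves $\mu$, has bounded distortion, and takes atoms of $\cP_{k+R}$ to atoms of $\cP_{k+R}$. By \eqref{eq:measure}, the conditional expectation of $Y_k$ with respect to $\mu$ satisfies
\[ \mathbb E(Y_k\mid\cP_{k-2})\geq e^{r_{k-2}-r_k}\,\Gamma_k^{K,R}-V . \]
When $k$ runs over a residue class modulo $R+2$, the functions $Y_k-\mathbb E(Y_k\mid\cP_{k-2})$ are bounded martingale differences. So their averages tend to zero $\mu$-almost everywhere. On the other hand,
\[ \sum_{k=2}^nY_k(x)\leq-(R+2)\log|\cP_{n+R}(x)| . \]
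Letting $n$ and then $K$ tend to infinity, we get $-\frac1n\log|\cP_n(x)|\to\infty$ almost everywhere. Lemma \ref{lem:dimension} concludes the proof.
\end{proof}

Large slopes force large losses. To make this precise, define $p:X\to(0,1)$ by
\[ p(\xi)=\exp\big(-r(\sigma^{-2}\xi)-r(\sigma^{-1}\xi)-r(\xi)\big). \]

\begin{cor}\label{cor:slopes}
If
\[ \sup_K\ \liminf_{n\to\infty}\frac1n\sum_{k=2}^np(\sigma^k\xi)\min\{K,|\omega_k|\}=\infty, \]
then $\dim_P(\mu)=0$. This holds, in particular, if $f$ is divergent.
\end{cor}

\begin{proof}
Choose $a$ with $|\omega_k(a)|=|\omega_k|$. A tower of level $k+1$ has at least two floors in $I^k_a$. If $J$ is the lowest of them, then $f_k(J)\subset I^k$ is also an atom of $\cP_{k+1}$. The shorter of $J$ and $f_k(J)$ has length at most $e^{V-|\omega_k|}|I^k|$. By \eqref{eq:measure},
\[ e^{r_{k-2}-r_k}\,\Gamma_k^{K,1}\geq c\,p(\sigma^k\xi)\big(\min\{K,|\omega_k|\}-V\big), \]
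and Lemma \ref{lem:criterion} applies. If $f$ is divergent, the averages in the statement converge to $K\int p\,dm$.
\end{proof}

\subsection{The central vector is not integrable}\label{sc:heavy}

In view of Lemma \ref{lem:dichotomy} and Corollary \ref{cor:slopes}, what we need in higher genus is the following.

\begin{prop}\label{prop:heavy}
If $g\geq2$ and $b\in\R^\Sigma_0$ is not zero, then
\[ \int_Xp\,|w_b|\,dm=\infty . \]
\end{prop}

We prepare the proof with two lemmas. For a marked surface $S$ and a class $w\in\C^d=H_1(S,\Sigma;\C)$, define the seminorm
\[ \|w\|_S=\sup\left\{\Big|\int_w\alpha\Big|\ :\ \alpha\text{ holomorphic on }S,\ \ \|\alpha\|^2:=\frac i2\int_S\alpha\wedge\bar\alpha\leq1\right\}. \]
It depends only on the marked conformal structure. We write $\|w\|_{\lambda,\tau}$ when $S=S(\lambda,\tau)$. The isomorphisms of Section \ref{sc:RV} give, for $(\lambda,\tau)\in X$ and $t\in\R$,
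\begin{equation}\label{eq:equivariance}
\|w\|_{\lambda,\,e^{-2t}\tau}=\|Z_{0,k}w\|_{\lambda^k,\,e^{-2(t-r_k)}\tau^k}.
\end{equation}

We will use two classical facts. First, the periods $\zeta_a$ are holomorphic local coordinates on the space of marked translation surfaces, and locally on this space there are bases of holomorphic differentials whose relative periods depend holomorphically on $\zeta$. Second, Riemann's bilinear relations: if $\mathbf a_1,\dots,\mathbf a_g,\mathbf b_1,\dots,\mathbf b_g$ is a real symplectic basis of $H$, there is a unique basis of holomorphic differentials with $\int_{\mathbf a_l}\alpha_j=\delta_{jl}$, and
\begin{equation}\label{eq:bilinear}
\|\alpha_j\|^2=\im\int_{\mathbf b_j}\alpha_j .
\end{equation}

\begin{lem}\label{lem:norms}
There is $C>0$ for which the following assertions hold.
\begin{enumerate}
\item If $S$ is the image of $S(\xi)$, $\xi\in X$, under an orientation preserving linear map of dilatation $K$, then $\|w\|_S\leq C\sqrt K\,|w|$ for all $w\in\C^d$.
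\item If $\xi\in X$, $L\subset H$ is Lagrangian and $u\in L\otimes\C$, then $|u|\leq C\|u\|_{S(\xi)}$. In particular this holds for all $u\in H$.
\item For $(\lambda,\tau)\in\cC$ and $b\in\R^\Sigma_0$ there is a unique $\rho_b(\lambda,\tau)\in\R^d$ with $\partial\rho_b=b$ and $\|\rho_b\|_{\lambda,\tau}=0$. It is a real analytic function of $(\lambda,\tau)$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $X$ is relatively compact, the surface $S$ in (1) is the image of a fixed surface $S_0$ by a $CK$-quasiconformal map which respects the markings. Let $\alpha$ be holomorphic on $S$ with $\|\alpha\|\leq1$. Pull it back to a coordinate disc of $S_0$, and let $\psi$ be the real or the imaginary part of a primitive. The function $\psi$ satisfies the maximum and minimum principles, and its Dirichlet integral is at most $CK$. By Fubini's theorem and the Cauchy--Schwarz inequality, its oscillation is at most $C\sqrt K$ on some concentric circle of more than half the radius. The same bound then holds on the disc of half the radius. Paths representing the basis of $H_1(S_0,\Sigma;\Z)$ are covered by finitely many such discs. This proves (1).

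Take a symplectic basis whose vectors $\mathbf a_j$ span $L$. For $u=\sum u_j\mathbf a_j$ we have $u_j=\int_u\alpha_j$. So on every surface the seminorm is a norm on $L\otimes\C$, and (2) follows by compactness. In particular $u\mapsto\int_u$ is injective on $H$. By counting dimensions, it is a real linear isomorphism from $H$ to the dual of the space of holomorphic differentials. As $\partial^{-1}(b)$ is a translate of $H$, this gives (3).
\end{proof}

The second lemma is a local form of the reflection principle for the Smirnov class.

\begin{lem}\label{lem:reflection}
Let $U$ be holomorphic on the upper half-plane, and let $J\subset\R$ be a bounded open interval such that $|U(s+iy)|\leq C/y$ for $s\in J$ and $0<y\leq1$. Suppose that, for a sequence $y_n\to0$,
\begin{itemize}
\item the functions $\log^+|U(\cdot+iy_n)|$ are bounded in $L^2(J)$, and
\item $U(\cdot+iy_n)$ converges in measure to a real valued function $\phi\in L^1(J)$.
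\end{itemize}
Then $U$ extends holomorphically across $J$, and $U=\phi$ almost everywhere on $J$.
\end{lem}

\begin{proof}
Let $D$ be an upper half-disc of radius at most $1/2$ whose diameter $J'$ has closure in $J$. Denote by $\nu_z$ its harmonic measure seen from $z\in D$. The function $v=\log(1+|U|)$ is subharmonic, so
\[ v(z+iy_n)\leq\int_{\partial D}v(\cdot+iy_n)\,d\nu_z . \]
On the circular arc the integrands are dominated by the integrable function $\log(1+C/y)$, where $y$ is the imaginary part. On $J'$ they converge in $L^1$ to $\log(1+|\phi|)$. So we can pass to the limit.

Let $D'$ be the concentric half-disc of half the radius. For $z\in D'$ the density of $\nu_z$ on the arc is uniformly bounded, and we obtain
\[ v(z)\leq C+\int_{J'}\log(1+|\phi|)\,d\nu_z . \]
On $J'$, the measure $\nu_z$ is smaller than the harmonic measure of the half-plane. By Jensen's inequality, $|U|\leq C(1+\Phi)$ on $D'$, where $\Phi$ is the Poisson integral of $|\phi|1_{J'}$. Hence $U$ is integrable on $D'$. Moreover, on compact parts of the open diameter of $D'$ the functions $U(\cdot+iy_n)$ are uniformly integrable, so they converge to $\phi$ in $L^1$.

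Extend $U$ to the lower half-plane by $U(\bar z)=\overline{U(z)}$, and apply Stokes' formula, against a test function, on $\{|\im z|>y_n\}$. Since $\phi$ is real, the two boundary terms cancel in the limit. So the extension satisfies the Cauchy--Riemann equation in the sense of distributions near the centre of $D$, and is holomorphic there. This centre is an arbitrary point of $J$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:heavy}]
Suppose that the integral is finite. The function $p$ is bounded below on some open ball $O$ with closure in $\cC$, so $w_b$ is Lebesgue integrable on $O$. For $\xi=(\lambda,\tau)\in X$ and $t\in\R$ put
\[ n_t(\xi)=\|w_b(\xi)\|_{\lambda,\,e^{-2t}\tau}. \]
By \eqref{eq:equivariance},
\begin{equation}\label{eq:shift}
n_{t+r_k}(\xi)=n_t(\sigma^k\xi).
\end{equation}

\smallskip
\textbf{Step 1: a moment estimate.} We have $\log^+|w_b|\leq\log^+(p|w_b|)+\log(1/p)$, and $r$ has an exponential moment. So $r$ and $\log^+|w_b|$ have moments of all orders. For $r_k\leq t<r_{k+1}$, \eqref{eq:shift} and Lemma \ref{lem:norms}(1) give $n_t(\xi)\leq Ce^{t-r_k}|w_b(\sigma^k\xi)|$. Since $r_k\geq k/2$,
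\[ \int_0^{t_1}(\log^+n_t(\xi))^2\,dt\leq\sum_{0\leq k\leq2t_1}\Psi(\sigma^k\xi),\qquad\Psi=r\,(C+r+\log^+|w_b|)^2\in L^1(m). \]
Normalizing a point of $O$ to a point of $X$ shifts $t$ by a bounded amount, and takes the Lebesgue measure on $O$ to a measure bounded by $Cm$. Thus, for large $t_1$,
\[ \frac1{t_1}\int_{t_1}^{2t_1}\int_O\big(\log^+\|w_b(\lambda,\tau)\|_{\lambda,\,e^{-2t}\tau}\big)^2\,d\lambda\,d\tau\,dt\leq C . \]

Choose a smaller ball $O'$ and a bounded open interval $J\ni0$ such that the shears $(\lambda,\tau)\mapsto(\lambda+s\tau,\tau)$, $s\in J$, take $O'$ into $O$. These shears preserve Lebesgue measure. Given $(\lambda,\tau)\in O'$, write
\[ w(s)=w_b(\lambda+s\tau,\tau). \]
For $z$ in the upper half-plane, let $S_z$ be the image of $S(\lambda,\tau)$ under the linear map $x_1+ix_2\mapsto x_1+zx_2$, and write $\|\cdot\|_z=\|\cdot\|_{S_z}$. This surface has periods $\lambda+z\tau$, so it depends holomorphically on $z$. For $s\in J$ we have $S_{s+iy}=S(\lambda+s\tau,y\tau)$.

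By Fubini's theorem and Fatou's lemma, almost every $(\lambda,\tau)\in O'$ has the following properties. The Oseledets splitting exists at $(\lambda+s\tau,\tau)$ for $s=0$ and for almost every $s\in J$. The function $w(s)$ is integrable on $J$. There is a sequence $y_n\to0$ with
\begin{equation}\label{eq:L2}
\sup_n\int_J\big(\log^+\|w(s)\|_{s+iy_n}\big)^2\,ds<\infty .
\end{equation}

\smallskip
\textbf{Step 2: the function $w(s)$ is analytic.} Fix such a point $(\lambda,\tau)$; in this step constants may depend on it. The spaces $L=E^u$ and $E^u\oplus E^c$ do not depend on $s$, and $\partial w(s)=b$. Hence $w(s)-w(0)\in L$. Choose a symplectic basis of $H$ whose vectors $\mathbf a_j$ span $L$, and write
\[ w(s)=w(0)-\sum_j\phi_j(s)\,\mathbf a_j . \]
The functions $\phi_j$ are real and integrable on $J$. Let $\alpha_j(z)$ be the corresponding normalized differentials on $S_z$. The functions
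\[ U_j(z)=\int_{w(0)}\alpha_j(z) \]
are holomorphic, and $U_j(z)-\phi_j(s)=\int_{w(s)}\alpha_j(z)$. Therefore
\begin{equation}\label{eq:key}
|U_j(s+iy)-\phi_j(s)|\leq\|\alpha_j(s+iy)\|\ \|w(s)\|_{s+iy}.
\end{equation}

By \eqref{eq:bilinear}, $\|\alpha_j(z)\|^2$ is a positive harmonic function. So, for $0<y\leq1$, the function $s\mapsto\|\alpha_j(s+iy)\|^2$ is at most $C/y$ on $J$, has integral at most $C$ over $J$, and converges almost everywhere as $y\to0$. We claim that the limit is zero. Every linear form on the space of holomorphic differentials is given by integration over some $u=\sum u_l\mathbf a_l\in L\otimes\C$, so
\[ \|\alpha_j(z)\|=\sup_{0\neq u\in L\otimes\C}\frac{|u_j|}{\|u\|_z}. \]
For almost every $s$, \eqref{eq:equivariance} and Lemma \ref{lem:norms}(2) give a sequence $y'_k\to0$ such that $\|u\|_{s+iy'_k}\geq c\,|Z_{0,k}u|$ on $L\otimes\C$, where the matrices are those of the point $(\lambda+s\tau,\tau)$. As $L$ is the unstable space of this point, the supremum tends to zero along $y'_k$. This proves the claim.

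We can now check the hypotheses of Lemma \ref{lem:reflection}. The claim, \eqref{eq:L2} and \eqref{eq:key} show that $U_j(\cdot+iy_n)\to\phi_j$ in measure. The $L^1$ bounds for $\phi_j$ and $\|\alpha_j\|^2$, together with \eqref{eq:L2} and \eqref{eq:key}, show that $\log^+|U_j(\cdot+iy_n)|$ is bounded in $L^2(J)$. Finally, Lemma \ref{lem:norms}(1) gives
\begin{equation}\label{eq:sqrt}
\|v\|_{s+iy}\leq Cy^{-1/2}|v|\qquad(v\in\C^d,\ s\in J,\ 0<y\leq1),
\end{equation}
whence $|U_j(s+iy)|\leq C/y$. We conclude that $U_j$ extends holomorphically across $J$, where it equals $\phi_j$ almost everywhere.

\smallskip
\textbf{Step 3: $w_b=\rho_b$ almost everywhere.} The class $W(z)=w(0)-\sum_jU_j(z)\,\mathbf a_j$ annihilates every $\alpha_j(z)$, so $\|W(z)\|_z=0$. By Step 2, $|W(s+iy)-w(s)|=O(y)$ for almost every $s\in J$. Hence, by \eqref{eq:sqrt},
\[ \|w(s)\|_{s+iy}=\|w(s)-W(s+iy)\|_{s+iy}=O(y^{1/2}). \]
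By Fubini's theorem, $n_t(\xi)\to0$ as $t\to\infty$ for $\xi$ in a set of positive measure. For each fixed $t\in\R$, \eqref{eq:shift} shows that $n_t(\sigma^k\xi)\to0$ on this set. Since $\sigma$ is ergodic, $n_t=0$ almost everywhere. As $t$ is arbitrary, $w_b=\rho_b$ almost everywhere on $\cC$. By continuity, the analytic function $\rho=\rho_b$ inherits the invariance of $w_b$:
\begin{equation}\label{eq:homogeneous}
\rho(\lambda,y\tau)=\rho(\lambda,\tau)\qquad\text{for all }(\lambda,\tau)\in\cC,\ y>0 .
\end{equation}

\smallskip
\textbf{Step 4: the identity \eqref{eq:homogeneous} is impossible.} This is close to the results of Eskin, Filip and Wright \cite{EFW} on the algebraic hull of the cocycle, but there is a direct argument. Let
\[ u_a=\frac{\partial\rho}{\partial\lambda_a},\qquad v_a=\frac{\partial\rho}{\partial\tau_a}. \]
These vectors lie in $H$, because $\rho$ has constant boundary. Let $\alpha(\zeta)$ be a holomorphic family of holomorphic differentials, and differentiate the identity $\int_{\rho(\zeta)}\alpha(\zeta)=0$ with respect to $\bar\zeta_a$. We get
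\begin{equation}\label{eq:dbar}
\|u_a+iv_a\|_{\lambda,\tau}=0 .
\end{equation}
By \eqref{eq:homogeneous}, the same derivatives at the point $(\lambda,y\tau)$ are $u_a$ and $v_a/y$. So, for $(\lambda,\tau)\in X$ and $y\leq1$,
\[ \|v_a\|_{\lambda,y\tau}=y\,\|u_a\|_{\lambda,y\tau}\leq Cy^{1/2}|u_a| . \]
Take $y=e^{-2r_k}$. By \eqref{eq:equivariance} and Lemma \ref{lem:norms}(2), $|Z_{0,k}v_a|\leq Ce^{-r_k}|u_a|$. Thus $v_a$ lies almost everywhere in the Oseledets line of the lowest exponent. By homogeneity and continuity, $v_a=c_a\Omega\lambda$ on all of $\cC$, with $c_a$ real analytic. The class $\Omega\zeta$ is dual to a holomorphic differential, so its seminorm is zero. Subtracting $ic_a\Omega\zeta$ in \eqref{eq:dbar}, we see that the vector $u_a+c_a\Omega\tau\in H$ has zero seminorm, and hence vanishes. We have shown that
\[ \frac{\partial\rho}{\partial\tau_a}=c_a\,\Omega\lambda,\qquad\frac{\partial\rho}{\partial\lambda_a}=-c_a\,\Omega\tau . \]

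Let $(\mathbf e_a)$ be the standard basis of $\R^d$. Equality of the mixed derivatives in $\tau_a$ and $\lambda_{a'}$ gives
\[ c_a\,\Omega\mathbf e_{a'}+c_{a'}\,\Omega\mathbf e_a\in\R\,\Omega\lambda+\R\,\Omega\tau . \]
Consequently $\big(\sum_ac_ax_a\big)\Omega x\in\R\,\Omega\lambda+\R\,\Omega\tau$ for every $x\in\R^d$. Since $\Omega$ has rank $2g\geq4$, the vector $\Omega x$ is outside this plane for a dense set of $x$. So all $c_a$ vanish, and $\rho$ is constant on $\cC$. But the integral of the defining differential over $\rho$ is zero, that is, $\sum_a\rho_a\zeta_a=0$ for all $\zeta$ in an open set. Hence $\rho=0$, which contradicts $\partial\rho=b\neq0$.
\end{proof}

\subsection{Zero mean nonlinearity}

\begin{prop}\label{prop:zero}
Suppose that $\cN(f)=0$. If $f$ is recurrent and $b=0$, then $h$ is a $C^1$ diffeomorphism. In all other cases $\dim_P(\mu)=0$.
\end{prop}

\begin{proof}
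By Corollary \ref{cor:slopes} we may assume that $f$ is recurrent. Then $h$ is a homeomorphism and, by Lemmas \ref{lem:dichotomy} and \ref{lem:mixing},
\begin{equation}\label{eq:affine}
\big|\log Df_k-w_b(\sigma^k\xi)_a\big|\leq Ce^{-ck}\qquad\text{on }I^k_a .
\end{equation}

\smallskip
\textbf{The case $b=0$.} Cutting an orbit segment at its first and last visits to each $I^k$, we write any Birkhoff sum of $\log Df$ as a sum of values of the functions $\log Df_k$, with at most $2\|Z_k\|$ terms for each $k$. Since $\|Z_k\|$ grows subexponentially, \eqref{eq:affine} shows that the Birkhoff sums are uniformly bounded. Lemma \ref{lem:GH} applies.

\smallskip
\textbf{The case $b\neq0$, $g\geq2$.} For every $K$,
\[ \frac1n\sum_{k=2}^np(\sigma^k\xi)\min\{K,|w_b(\sigma^k\xi)|\}\longrightarrow\int_Xp\,\min\{K,|w_b|\}\,dm . \]
For rational $b$ this is part of the definition of a typical point. It extends to all $b$, because a change of $b$ by at most $1/N$ changes the integrand by at most $\min\{K,F/N\}$, whose mean tends to zero as $N\to\infty$. By \eqref{eq:affine} we may replace $w_b(\sigma^k\xi)$ by $\omega_k$. By Proposition \ref{prop:heavy} the limit tends to infinity with $K$, so Corollary \ref{cor:slopes} applies.

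\smallskip
\textbf{The case $b\neq0$, $g=1$.} Here we use almost periodic towers with different multipliers, as in \cite{Tr2}. The surfaces are flat tori with $d-1\geq2$ marked points. Choose $(\lambda^*,\tau^*)\in X$ such that the vertical flow is periodic and the marked points lie on distinct closed leaves. This is a condition on $\lambda^*$ only, so we may also ask that $r\circ\sigma^{-1}+r\circ\sigma^{-2}$ be bounded on a neighbourhood $O\subset X$ of this point. Let $\ell(\lambda)+i\ell(\tau)$ be the period, on $S(\lambda,\tau)$, of the homology class of these closed leaves. Then $\ell$ is a non-zero linear form and $\ell(\lambda^*)=0$.

The leaves through the marked points cut the torus into $d-1$ cylinders. In the $i$-th cylinder pick a periodic point $x_i$ of the IET $(\pi,\lambda^*)$ whose orbit avoids the endpoints of the intervals, and let $n_i$ be its period. The Birkhoff sum of a piecewise constant function $w\in\R^d$ over this orbit is the intersection number of the closed leaf with the class $w$. For adjacent cylinders these sums differ, up to sign, by the entry of $\partial w$ at the marked point between them. Hence one of the sums has absolute value at least $|\partial w|/2$.

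If $O$ and $\epsilon>0$ are small and $(\lambda,\tau)\in O$, then under the IET $(\pi,\lambda)$ the interval $(x_i-2\epsilon,x_i+2\epsilon)$ follows the itinerary of $x_i$ for $n_i$ steps and comes back translated by $\pm\ell(\lambda)$. So the points of $(x_i-\epsilon,x_i+\epsilon)$ repeat this itinerary at least $\lfloor\epsilon/|\ell(\lambda)|\rfloor$ times, both forwards and backwards.

Suppose now that $k$ is large and $\sigma^k\xi\in O$. Put $M=1/|\ell(\lambda^k)|$, which we may assume to be at least $1$. By the above and \eqref{eq:affine}, there are a set $B\subset I^k$ with $\mu(B)=2\epsilon\mu(I^k)$ and an integer $j$, positive or negative, such that
\[ |j|\leq CM,\qquad\log Df_k^j\geq cM-C\quad\text{on }B . \]
The torus $S(e^t\lambda^k,e^{-t}\tau^k)$ has a closed geodesic of length at most $e^t/M+Ce^{-t}$. As $X$ is relatively compact, no difference $r_{k+i}-r_k$ lies between $C$ and $\log M-C$. Since $r\geq\log2$, there is an $R$, independent of $k$ and $f$, such that
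\[ (|j|+1)\,\mu(I^{k+R})\leq\epsilon\,\mu(I^k). \]
So the points $x\in B$ whose $f_k$-orbit avoids $I^{k+R}$ between the times $0$ and $j$ have measure at least $\epsilon\mu(I^k)$. For such a point, $f_k^j$ takes $\cP_{k+R}(x)$ to a floor of the same tower contained in $I^k$. By bounded distortion, $|\cP_{k+R}(x)|\leq Ce^{-cM}|I^k|$. Therefore
\[ e^{r_{k-2}-r_k}\,\Gamma_k^{K,R}\geq c\,\min\{K,1/|\ell(\lambda^k)|\}-C, \]
with constants independent of $K$. The function $1/|\ell|$ is not integrable on $O$. By the ergodic theorem, the hypothesis of Lemma \ref{lem:criterion} holds.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
If $f$ is affine, then $\omega_k=Z_{0,k}\omega_0$ and $b=\partial\omega_0$. So $f$ is recurrent with $b=0$ exactly when $\omega_0\in E^s$, and the first assertion follows from Proposition \ref{prop:zero}. So does the second, because $\dim_H(\mu)$ is at least the H\"older exponent of $h$.
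\end{proof}

\subsection{Non-zero mean nonlinearity}

Here we follow the idea, used by Graczyk and \'Swi\k{a}tek \cite{GS} for critical circle maps, of finding a definite discrepancy between $\mu$ and Lebesgue measure at many scales.

\begin{prop}\label{prop:nonzero}
If $\cN(f)\neq0$, then $\dim_P(\mu)<1$.
\end{prop}

\begin{proof}
By Corollary \ref{cor:slopes} we may assume that $f$ is recurrent. Fix a rational $\kappa_*>0$ such that $\min\{\kappa,\kappa\circ\sigma\}\geq\kappa_*$ on a set of positive measure. Let $k$ be a large time with $\kappa_k,\kappa_{k+1}\geq\kappa_*$. Choose $a$ so that the tower over $I^k_a$ has Lebesgue measure at least $1/d$. By Lemma \ref{lem:mixing} and bounded distortion, $D\log Df_k$ has constant sign on $I^k_a$, and
\[ |D\log Df_k|\geq\frac{|\cN(f)|\,e^{-V}}{2d\,|I^k_a|}. \]

A tower of level $k+2$ has at least four floors in $I^k_a$. Hence there are three of them, $J_1,J_2,J_3$ from left to right, whose images under $f_k$ are floors of the same tower. By Lemma \ref{lem:bounds}, $|J_2|\geq\kappa_*^2|I^k_a|$. So the logarithms of $|f_k(J_1)|/|J_1|$ and $|f_k(J_3)|/|J_3|$ differ by at least $4\epsilon$, where $\epsilon>0$ does not depend on $k$. It follows that $I^k$ contains two atoms of $\cP_{k+2}$ which have the same $\mu$-measure and whose lengths are in a ratio at least $e^{2\epsilon}$.

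For $R\geq2$, every $J\in\cP_{k-R-1}$ contains a floor $f^j(I^{k-R}_{a_0})$. By \eqref{eq:lipschitz}, the oscillation of $\log Df^j$ on $I^k$ is at most $C\delta_{k-R,k-1}$. For large enough integers $R$ and $R'$, the conditions
\[ \kappa_k,\kappa_{k+1}\geq\kappa_*,\qquad C\delta_{k-R,k-1}\leq\epsilon,\qquad r_{k+2}-r_{k-R-1}\leq R' \]
hold for a set of times $k$ of positive density; here $\epsilon/C$ may be taken rational. At such a time every $J\in\cP_{k-R-1}$ contains two atoms of $\cP_{k+2}$ which have the same $\mu$-measure, at least $c\mu(J)$, and whose lengths are in a ratio at least $e^\epsilon$. Let $m_i$ and $l_i$ be the relative $\mu$-measures and the relative lengths of the atoms of $\cP_{k+2}$ in $J$. For one of our two atoms $|\log(l_i/m_i)|\geq\epsilon/2$, so
\[ \sum_i\sqrt{m_il_i}=1-\frac12\sum_i\big(\sqrt{m_i}-\sqrt{l_i}\,\big)^2\leq1-c . \]

Consider the sums
\[ \Phi_n=\sum_{J\in\cP_n}\sqrt{\mu(J)\,|J|}=\int_I\sqrt{\frac{|\cP_n(x)|}{\mu(\cP_n(x))}}\ d\mu(x). \]
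They are non-increasing by the Cauchy--Schwarz inequality, and we have shown that $\Phi_{k+2}\leq(1-c)\Phi_{k-R-1}$ for a set of times of positive density. Hence $\Phi_n\leq Ce^{-c_1n}$ for some $c_1>0$. By the Borel--Cantelli lemma, for $\mu$-almost every $x$ and all large $n$,
\[ |\cP_n(x)|\leq e^{-c_1n}\mu(\cP_n(x))\leq e^{-c_1n-r_n}. \]
Lemma \ref{lem:dimension} gives $\dim_P(\mu)\leq\theta/(\theta+c_1)<1$. This completes the proof of the proposition and of Theorem \ref{thm:main}.
\end{proof}

\end{document}
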